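\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
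\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\OL}{\mathcal{O}_L}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\inv}{\widehat{\delta}}
\newcommand\norm[1]{\lVert#1\rVert}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\id}{id}

\title[Cocycle actions and $\Gamma$-kernels on finite SSA $C^*$-algebras]{Cocycle actions and $\Gamma$-kernels on \\ finite strongly self-absorbing $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be the Jiang--Su algebra $\cZ$ or a UHF algebra of infinite type, and let $\Gamma$ be any countable torsion-free amenable group. We classify the strongly outer cocycle actions of $\Gamma$ on $D$. Their cocycle conjugacy classes form a group under the tensor product, this group is $bu_\otimes^0(\cB\Gamma;\R/K_0(D))$, and passing to the associated bundle over $\cB\Gamma$ is the Bockstein homomorphism. Strongly outer $\Gamma$-kernels form a group as well, and those with vanishing lifting obstruction make up the subgroup $bsu_\otimes^0(\cB\Gamma;\R/K_0(D))$. For $\cZ$ this subgroup is everything, which gives an analogue of Ocneanu's classification of $\Gamma$-kernels. In particular, the strongly outer $\Z^4$-kernels on $\cZ$ are parametrised by a circle. The proof lifts trivialisations of $2$-cocycles along the trace-kernel extension, and realises the invariant by gluing an AF algebra to $\Oi$.
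\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
Symmetries of an operator algebra $A$ often compose only up to inner automorphisms. Such a symmetry of a countable group $\Gamma$ is a $\Gamma$-kernel, that is, a homomorphism $\Gamma\to\Out(A)$. If $A$ has trivial centre, it comes from a cocycle action exactly when its lifting obstruction in $H^3(\Gamma,\T)$ vanishes. For amenable $\Gamma$ and the hyperfinite $II_1$-factor $\cR$ everything is known by the work of Connes, Jones and Ocneanu \cite{Con,Jon,Ocn}: there is only one outer cocycle action, and the obstruction classifies injective $\Gamma$-kernels.

The $C^*$-algebras closest to $\cR$ are the finite strongly self-absorbing (SSA) ones. Apart from $\C$, those that satisfy the UCT are the Jiang--Su algebra $\cZ$ and the UHF algebras of infinite type. Let $D$ be one of them. An automorphism of $D$ is \emph{strongly outer} if its extension to the weak closure $\cR$ of $D$ is outer. This paper determines what becomes of the Connes--Jones--Ocneanu theorem when $\cR$ is replaced by $D$ and $\Gamma$ is torsion-free.

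The purely infinite case suggests that the answer is topological. By Gabe--Szab\'o \cite{GS} and Meyer \cite{Mey21}, outer actions of a torsion-free amenable group on a stable Kirchberg algebra correspond to bundles over $\cB\Gamma$. Izumi \cite{Izu} used this to classify $\Z^n$-kernels on SSA Kirchberg algebras in the bootstrap class. Gir\'on Pacheco, Izumi and Pennig \cite{GIP} described cocycle actions and $\Gamma$-kernels as cohomology classes with coefficients in crossed modules $\cG$ and constructed a transformation
\begin{equation}\label{eqn:trafo}
    H^1(\Gamma,\cG)\to[\cB\Gamma,\cB^D\cG]\ .
\end{equation}
Pennig and Tridimas \cite{PT} then proved that its target is part of a cohomology theory for every SSA algebra. For cocycle actions on $D$ the target is $[\cB\Gamma,\cB\!\Aut_0(D\otimes\bK)]$. By Dadarlat--Pennig \cite{DP15,DP16} this is $bu_\otimes^1(\cB\Gamma;K_0(D))$, where $bu_\otimes=sl_1(KU)$ is the connected spectrum of units of $K$-theory. What this group sees of the dynamics on a finite algebra has remained open.

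Among infinite groups, Matui and Sato treated cocycle actions of $\Z^2$ and of the Klein bottle group \cite{MS12a,MS14}. Evington and Gir\'on Pacheco \cite{EGP} showed that the obstruction of a $\Gamma$-kernel on $D$ comes from $H^3(\Gamma,K_0(D)/\Z)$, so that it vanishes for $\cZ$. Finite group kernels with the Rokhlin property are classified in \cite{GPS}. For genuine actions, Szab\'o conjectured that $D$ carries only one strongly outer action of each torsion-free amenable group and proved this for many elementary amenable groups \cite{Sza19}. Gardella \cite{Gar} has recently proved the conjecture, as part of a classification of strongly outer actions on unital classifiable algebras by equivariant $KK$-theory and traces. That theorem does not apply to our objects: in general a cocycle action turns into an action only on a non-unital algebra, and a $\Gamma$-kernel with non-zero obstruction never does.

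It turns out that \eqref{eqn:trafo} is in general neither injective nor surjective, and that the classification is given by the same cohomology theory one degree lower and with different coefficients. Let $\cE_D(\Gamma)$ be the set of cocycle conjugacy classes of strongly outer cocycle actions on $D$, and let $\cF_D(\Gamma)$ be the set of conjugacy classes of strongly outer $\Gamma$-kernels. Both are abelian semigroups under the tensor product.

\begin{introthm}\label{thm:A}
Let $\Gamma$ be a countable torsion-free amenable group and let $D$ be $\cZ$ or a UHF algebra of infinite type. Then $\cE_D(\Gamma)$ is a group, and there is an isomorphism
\[
    \inv\colon\cE_D(\Gamma)\xrightarrow{\ \cong\ }bu_\otimes^0(\cB\Gamma;\R/K_0(D))\ .
\]
A strongly outer cocycle action can be perturbed to an action if and only if $\inv$ vanishes on it. Its bundle class in $bu_\otimes^1(\cB\Gamma;K_0(D))$ is the image of $\inv$ under the Bockstein homomorphism.
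\end{introthm}

Recall that $bu_\otimes\simeq\Sigma^2H\Z\vee bsu_\otimes$, where $bsu_\otimes$ has homotopy groups $\Z$ in degrees $4,6,8,\dots$ and no others \cite[Chapter~V]{May}. The component of $\inv$ in $H^2(\Gamma,\R/K_0(D))$ is the de la Harpe--Skandalis determinant of the $2$-cocycle. The other component is a higher determinant, and it survives the passage to $\Gamma$-kernels.

\begin{introthm}\label{thm:B}
With $\Gamma$ and $D$ as above, $\cF_D(\Gamma)$ is a group and there is an exact sequence
\[
    0\to bsu_\otimes^0(\cB\Gamma;\R/K_0(D))\to\cF_D(\Gamma)\xrightarrow{\ \ob\ }H^3(\Gamma,K_0(D)/\Z)\ .
\]
In particular, $\cF_{\cZ}(\Gamma)\cong bsu_\otimes^0(\cB\Gamma;\R/\Z)$.
\end{introthm}

No finiteness condition on $\cB\Gamma$ is needed. For UHF algebras we do not determine the image of $\ob$ in general. This is the realisation problem of \cite{Izu}, which is solved there for $\Z^n$. Figure~\ref{fig:Zn} shows the outcome for these groups. The first new phenomenon occurs for $\Z^4$: there is a circle of pairwise non-conjugate strongly outer $\Z^4$-kernels on $\cZ$, and each lifts to a cocycle action whose determinant class and bundle are trivial.

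\begin{figure}[htp]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
 & cocycle actions of $\Z^n$ & $\Z^n$-kernels\\
\hline
$\cR$ & $0$ & $H^3(\Z^n,\T)$\\
$\cZ$ & $\bigoplus_{k\ge1}H^{2k}(\Z^n,\T)$ & $\bigoplus_{k\ge2}H^{2k}(\Z^n,\T)$\\
UHF & $\bigoplus_{k\ge1}H^{2k}(\Z^n,\R/K_0)$ & $H^3(\Z^n,K_0/\Z)\oplus\bigoplus_{k\ge2}H^{2k}(\Z^n,\R/K_0)$\\
\hline
\end{tabular}
\caption{The classification for $\Z^n$ in the (strongly) outer case.}
\label{fig:Zn}
\end{figure}

The invariant arises as follows. A cocycle action makes the $K$-theory spectrum of $D$ into a local system over $\cB\Gamma$. On $\cR$ the $2$-cocycle is a coboundary, and this trivialises the local system after the coefficients are extended to $\R$. The class $\inv$ records the local system together with this trivialisation. The use of a $II_1$-factor to produce $\R/\Z$-valued classes follows an idea of Antonini, Azzali and Skandalis \cite{AAS}.

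The classification rests on three statements: every strongly outer $\Gamma$-kernel absorbs every strongly outer action, a $2$-cocycle with $\inv=0$ is a coboundary, and $\inv$ is onto. The first two come from a lifting theorem for the trace-kernel extension. Lifting along this extension is the method of Schafhauser \cite{Sch} and of \cite{CGSTW}, and Gardella \cite{Gar} developed it for actions. Averaging elements with orthogonal translates is taken from \cite{GS}, and the reparametrisation argument from \cite{Gab20}. Here we lift trivialisations of $2$-cocycles instead of homomorphisms, and we do so in relative commutants, where the obstruction of a $\Gamma$-kernel disappears. The main tool is a computation of the $K$-theory of the fixed points of the trace-kernel ideal. For surjectivity we glue an AF algebra to $\Oi$ along an interval and then collapse the interval, in the spirit of R\o rdam and Winter's description of $\cZ$ \cite{RW}.

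Section~\ref{sec:prelim} fixes notation and recalls the results we need from $KK$-theory and from the theory of $II_1$-factors. The invariant is constructed in Section~\ref{sec:inv}. Section~\ref{sec:lift} contains the lifting theorem, from which we derive absorption and the vanishing of $2$-cocycles in Section~\ref{sec:unique}. The invariant is realised in Section~\ref{sec:range}, and Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:main}. Two technical lemmas are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Conventions}
\begin{enumerate}[i)]
\item $\Gamma$ is a countable amenable group. It is torsion-free, except in Sections~\ref{sec:factors} and~\ref{sec:inv}.
\item $D$ is $\cZ$ or a UHF algebra of infinite type, $\tau$ is its trace and $\cR\supset D$ its weak closure. We have $K_0(D)=\Z[1/P]\subset\R$ for a set of primes $P$, which is empty for $\cZ$.
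\item $\otimes$ is the minimal tensor product of $C^*$-algebras, and the tensor product over $KU$ for $KU$-modules.
\item $\omega$ is a free ultrafilter on $\N$ or the cofinite filter, which we denote by $\infty$. The algebra $A_\omega$ is $\ell^\infty(A)$ modulo the sequences that tend to zero in norm along $\omega$. For a $II_1$-factor $N$, the analogous quotient for the $2$-norm is $N^\omega$.
\end{enumerate}

\subsection{Cocycle actions and \texorpdfstring{$\Gamma$}{Gamma}-kernels}
An \emph{anomalous action} on a unital $C^*$-algebra $A$ consists of automorphisms $\alpha_g$ and unitaries $u_{g,h}$ such that
\[
    \alpha_g\alpha_h=\Ad(u_{g,h})\alpha_{gh}\ ,\qquad
    \alpha_g(u_{h,k})u_{g,hk}=c(g,h,k)\,u_{g,h}u_{gh,k}
\]
with scalars $c(g,h,k)$. We normalise $\alpha_1=\id$ and $u_{g,1}=u_{1,g}=1$. Every $\Gamma$-kernel on $D$ lifts to an anomalous action, and its obstruction $\ob$ is the class of $c$. If $c=1$, then $(\alpha,u)$ is a \emph{cocycle action}. An anomalous action on $D$ is strongly outer if $\alpha_g$ is strongly outer for all $g\neq1$. The Bernoulli shift on $D\cong D^{\otimes\Gamma}$ is an example.

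The \emph{perturbation} of $(\alpha,u)$ by a map $w\colon\Gamma\to U(A)$ is
\[
    \alpha^w_g=\Ad(w_g)\alpha_g\ ,\qquad u^w_{g,h}=w_g\alpha_g(w_h)u_{g,h}w_{gh}^*\ .
\]
A \emph{cocycle morphism} $(\varphi,w)\colon(A,\alpha,u)\to(B,\beta,v)$ is a unital $*$-homomorphism $\varphi$ with a map $w\colon \Gamma\to U(B)$ such that $\varphi\alpha_g=\beta_g^w\varphi$ and $\varphi(u_{g,h})=v^w_{g,h}$. It is a \emph{cocycle conjugacy} if $\varphi$ is bijective.

\begin{defn}
A \emph{trivialisation} of a cocycle action $(\alpha,u)$ is a map $w$ with $u^w=1$. Two trivialisations are \emph{equivalent} if $w'_g=vw_g\alpha_g(v)^*$ for some unitary $v$ and all $g$.
\end{defn}

A trivialisation is the same as a cocycle morphism out of $\C$, or an equivariant structure on the Hilbert module $A$. If $u=1$, it is a $1$-cocycle.

\subsection{\texorpdfstring{$K$}{K}-theory as a local system}
We use $K$-theory as a lax symmetric monoidal functor $K$ into the $\infty$-category of $KU$-modules. It turns extensions into fibre sequences and preserves filtered colimits. It extends to $C^*$-categories, where it inverts unitary equivalences and Morita equivalences \cite{BE,BEL,BLP}. Hence $K$ is a functor on the $(2,1)$-category of unital $C^*$-algebras, unital homomorphisms and unitary intertwiners. A cocycle action is a pseudofunctor from $\Gamma$ to this category, so it makes $K(A)$ into a \emph{local system}, i.e.\ a functor from $\cB\Gamma$ to $KU$-modules. Equivalently, this is the $K$-theory of the compact operators on any full equivariant Hilbert $A$-module, for example of the Packer--Raeburn stabilisation $A\otimes\bK(\ell^2\Gamma)$. Cocycle morphisms induce maps of local systems. In particular, a trivialisation gives a map $[w]\colon KU\to K(A)$ from the constant system.

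Put $K^h_i(A)=\pi_iK(A)^{h\Gamma}$. As $\cB\Gamma$ is a countable complex, this is the colimit of the groups $K^h_i(A_0)$ over the separable invariant subalgebras $A_0\subset A$. For a genuine action there is a natural map
\[
    \theta\colon K_i(A^\Gamma)\to K^h_i(A)\ .
\]
For a rational vector space $V$ let $KU_V$ be $KU$ with coefficients in $V$, regarded as a constant system. Homotopy classes of maps into it are given by
\begin{equation}\label{eqn:injective}
    [L,KU_V]\cong\Hom(\pi_0L_{h\Gamma},V)\ .
\end{equation}

The following is a well-known form of the Baum--Connes conjecture for $\Gamma$; compare \cite[Section~3]{Mey21}.

\begin{prop}\label{prop:HK}
Let $\Gamma$ be torsion-free and amenable.
\begin{enumerate}[(1)]
\item Let $A,B$ be separable $\Gamma$-algebras such that $A$ satisfies the UCT. Then $KK^\Gamma(A,B)$ is the group of homotopy classes of maps of local systems $K(A)\to K(B)$.
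\item Every local system with countable homotopy groups is equivalent to $K(A)$ for a separable nuclear $\Gamma$-algebra $A$ that satisfies the UCT.
\end{enumerate}
\end{prop}
\begin{proof}
We work in the stable $\infty$-category $KK^\Gamma$ of \cite{BEL}. The map of spectra $KK^\Gamma(A,B)\to KK(A,B)^{h\Gamma}$ is an equivalence if $A$ is induced from the trivial subgroup, because induction is left adjoint to restriction. By \cite{HK} and \cite[Theorem~8.5]{MN}, induced algebras generate $KK^\Gamma$ under suspensions, cones and countable sums. So the map is always an equivalence, and the UCT gives (1).

Thus $K$ is fully faithful on the subcategory generated in this way by $C_0(\Gamma)$. Its image is generated by the free local system, so it contains all systems with countable homotopy groups. The objects of this subcategory satisfy the UCT. They are represented by nuclear algebras, since up to suspension and stabilisation every $KK^\Gamma$-class comes from an equivariantly semisplit extension \cite{Tho00}.
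\end{proof}

\subsection{Cohomology vanishing for \texorpdfstring{$II_1$}{II1}-factors}\label{sec:factors}

\begin{thm}[{\cite[Theorem~0.1]{Pop}, \cite[Theorem~C]{PSV}}]\label{thm:Popa}
Every outer cocycle action of a countable amenable group on a $II_1$-factor $N$ has a trivialisation. Any two trivialisations are approximately equivalent in the $2$-norm, hence equivalent in an ultrapower $N^\omega$.
\end{thm}

\section{The invariant of a cocycle action}\label{sec:inv}

\subsection{The classifying infinite loop space}
Write $KU_D=K(D)\simeq KU[1/P]$. Consider pairs $(L,t)$ of a $KU_D$-module $L$ and a map $t\colon L\to KU_\R$. Let $\cX_D$ be the space of those pairs that are equivalent to the unit map $KU_D\to KU_\R$. The tensor product makes $\cX_D$ a connected infinite loop space. Since $t$ amounts to an equivalence $L\otimes KU_\R\simeq KU_\R$, we have a fibre sequence of infinite loop spaces
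\[
    \cX_D\to BSL_1(KU_D)\to BSL_1(KU_\R)\ .
\]

\begin{lemma}\label{lem:X}
For every CW-complex $Y$ we have $[Y,\cX_D]\cong bu_\otimes^0(Y;\R/K_0(D))$, and forgetting $t$ is the Bockstein homomorphism to $bu^1_\otimes(Y;K_0(D))$. Extension of scalars $[Y,\cX_\cZ]\to[Y,\cX_D]$ is surjective.
\end{lemma}
\begin{proof}
Write $SG$ for the Moore spectrum of an abelian group $G$. On the homotopy groups in degree $2k\ge2$, the maps $bu_\otimes\to sl_1(KU_D)\to sl_1(KU_\R)$ are the inclusions $\Z\subset K_0(D)\subset\R$. So the middle spectrum is $bu_\otimes\wedge SK_0(D)$. The last one is rational, so it is $bu_\otimes\wedge S\R$, and the map into it is determined by its effect on homotopy groups. The spectrum underlying $\cX_D$ is the cofibre of this map, which proves the first statement.

The map $\cX_\cZ\to\cX_D$ is the localisation of spectra that inverts $P$. The $P$-torsion subgroup $K_0(D)/\Z$ of $\R/\Z$ is divisible, so $\R/\Z\cong K_0(D)/\Z\oplus\R/K_0(D)$. The localisation is the projection onto the wedge summand belonging to the second group.
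\end{proof}

\subsection{The real trivialisation}
For a $II_1$-factor $N$, regarded as a $C^*$-algebra, the trace identifies $K(N)$ with $KU_\R$. In particular, unital homomorphisms between $II_1$-factors are $K$-equivalences.

\begin{lemma}\label{lem:t}
For every cocycle action on a $II_1$-factor $N$ there is an equivalence of local systems $t_N\colon K(N)\to KU_\R$ which induces the trace on $K_0(N)$. Up to homotopy the following holds.
\begin{enumerate}[(1)]
\item $t_{N'}\circ K(\varphi,w)=t_N$ for every cocycle morphism $(\varphi,w)\colon N\to N'$.
\item $t_N\circ[w]$ is the unit for every trivialisation $w$. For the trivial action, $t_N$ is a constant map of local systems.
\item The restriction of $t_{N\vt N'}$ to $K(N)\otimes K(N')$ is the product of $t_N$ and $t_{N'}$.
\item $t_N$ is compatible with pullback along homomorphisms of countable amenable groups.
\end{enumerate}
\end{lemma}
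\begin{proof}
Give $\cR$ the trivial action. A trivialisation $w$ in $N$ makes the first inclusion in
\[
    \cR\to N\vt\cR\leftarrow N
\]
a cocycle morphism. Both inclusions are $K$-equivalences, so we obtain $t_w\colon K(N)\to K(\cR)=KU_\R$. This map only depends on the equivalence class of $w$, and it is natural for cocycle morphisms that carry one trivialisation to another. For an outer cocycle action it is therefore independent of $w$, by Theorem~\ref{thm:Popa}.

In general, tensor $N$ with the Bernoulli shift on $\cR$. The result is outer and has a trivialisation $w$, and we let $t_N$ be the restriction of $t_w$ to $K(N)$. By the above, $t_N=t_{w'}$ whenever $w'$ is a trivialisation in $N$ itself. Properties (1), (2) and (4) are now immediate. For (3) we may assume that both factors have trivialisations. Tensoring the two zig-zags reduces the claim to $N=N'=\cR$ with the trivial action, where it can be checked on $\pi_0$.
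\end{proof}

\begin{defn}
Let $(\alpha,u)$ be a cocycle action on $D$. The local system $K(D)$ and the map $K(D)\to K(\cR)\xrightarrow{t_\cR}KU_\R$ define a map $\cB\Gamma\to\cX_D$. We denote its class by
\[
    \inv(\alpha,u)\in bu_\otimes^0(\cB\Gamma;\R/K_0(D))\ .
\]
\end{defn}

By Lemma~\ref{lem:t}, the class $\inv$ is invariant under cocycle conjugacy, additive under tensor products and natural in $\Gamma$. It vanishes for genuine actions, where the unit trivialises the pair $(K(D),t)$.

Let $\Delta_\tau\colon U(D)\to\R/K_0(D)$ be the de la Harpe--Skandalis determinant.

\begin{lemma}\label{lem:det}
The component of $\inv(\alpha,u)$ in $H^2(\Gamma,\R/K_0(D))$ is, up to a universal sign, the class of the cocycle $\Delta_\tau(u_{g,h})$.
\end{lemma}
\begin{proof}
After tensoring with a strongly outer action we can choose a trivialisation $w$ in $\cR$. By Lemma~\ref{lem:t}(2), the component in question is the primary obstruction to lifting $[w]$ along $K(D)\to K(\cR)$. We compute it on the bar construction. Over the vertex we take the unit of $D$, and over the edge $g$ the lift given by a norm-continuous path $\tilde w_g$ from $1$ to $w_g$ in $U(\cR)$. The obstruction on the $2$-simplex $(g,h)$ is then the class in $\pi_1(U(\cR),U(D))$ of the path
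\[
    \tilde w_g\,\alpha_g(\tilde w_h)\,u_{g,h}\,\tilde w_{gh}^*
\]
from $u_{g,h}$ to $1$. The determinant of paths identifies this group with $\R/K_0(D)$. It sends our path to $\Delta_\tau(u_{g,h})+d_g+d_h-d_{gh}$, where $d_g\in\R$ is the determinant of $\tilde w_g$.
\end{proof}

\section{Lifting trivialisations along the trace-kernel extension}\label{sec:lift}

\subsection{Relative commutants in sequence algebras}
We recall a standard consequence of strong self-absorption \cite{TW}. If $\omega$ is an ultrafilter and $T\subset D_\omega$ is a separable $C^*$-subalgebra, then
\begin{equation}\label{eqn:ssa}
    \text{$D$ embeds unitally into $D_\omega\cap T'$, uniquely up to unitary equivalence.}
\end{equation}
Let $S\subset D_\omega$ be $\C1$ or, only if $\omega$ is an ultrafilter, a unital copy of $D$. Put
\[
    C=D_\omega\cap S'\ ,\qquad\cM=\cR^\omega\cap S'\ .
\]
A copy of $D$ is conjugate to the constant one by \eqref{eqn:ssa}. Hence $\pi\colon C\to\cM$ is surjective \cite[Theorem~3.3]{KR}, and $\cM$ is a $II_1$-factor when $\omega$ is an ultrafilter. We write $J=\ker\pi$. Unitaries in $\cM$ are exponentials, so they lift to $C$.

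\begin{defn}
A cocycle action $(\beta,u)$ on $C$ is \emph{admissible} if for each $g\neq1$ the automorphism $\beta_g$ is the restriction of $\Ad(v_g)\alpha_g$, where $v_g\in U(D_\omega)$ and $\alpha_g$ is an automorphism of $D$ all of whose non-zero powers are strongly outer.
\end{defn}

Perturbations of admissible cocycle actions are admissible. Since $\Gamma$ is torsion-free, the automorphisms $\alpha_g$, $g\neq1$, of a strongly outer anomalous action have the required property.

\begin{lemma}\label{lem:seq}
Let $(\beta,u)$ be admissible and let $T\subset C$ be a separable invariant $C^*$-subalgebra.
\begin{enumerate}[(1)]
\item \emph{(Reindexing.)} Let $T_1\subset T_\infty$ be a separable invariant $C^*$-subalgebra containing $T$. There is a $*$-homomorphism $r\colon T_1\to C$ which commutes with all $\beta_g$, is the identity on $T$, and maps $T_1\cap(T\cap J)_\infty$ into $J$. If $\omega$ is an ultrafilter, then $\norm{r((x_k)_k)}\ge\liminf_k\norm{x_k}$.
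\item \emph{(Local units.)} Let $T_0\subset J$ be an invariant ideal of $T$. There is a positive contraction $e\in J\cap T'$, fixed by all $\beta_g$, which acts as a unit on $T_0$ and annihilates the annihilator of $T_0$ in $T$.
\item \emph{(Orthogonal translates.)} If $T\subset J$ and $e\in J$ is a positive contraction, then there are $a_1,a_2,\ldots\in J$ with
\[
    Ta_i=0\ ,\qquad a_i^*\beta_g(a_j)=\delta_{i,j}\,\delta_{g,1}\,e\ .
\]
\item If $\omega$ is an ultrafilter, then the induced cocycle action on $\cM$ is outer, and any two of its trivialisations are equivalent.
\end{enumerate}
\end{lemma}
\begin{proof}
See the appendix.
\end{proof}

\subsection{The \texorpdfstring{$K$}{K}-theory of the fixed points}\label{sec:fixed}
In this subsection $(\beta,u)$ is admissible and $u_{g,k}\in1+J$ for all $g,k$. Define
\[
    H=\{x\in C: u_{g,k}x=x=xu_{g,k}\text{ for all }g,k\}\ ,\qquad J_H=H\cap J\ ,\qquad I=J_H^\Gamma\ .
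\]
By the cocycle identity, $\beta$ preserves the group generated by the $u_{g,k}$. So $H$ is an invariant hereditary subalgebra on which $\beta$ is an action. Subtracting from $1$ an invariant local unit for the elements $u_{g,k}-1$, we obtain a positive contraction
\[
    h\in H^\Gamma\qquad\text{with}\qquad1-h\in J\ .
\]
The algebra $J_H$ is full in $J$. Indeed, given $x\in J$, Lemma~\ref{lem:seq} provides $a\in J$ with $u_{g,k}a=a$ such that $a^*a$ acts as a unit on $x$. Then $axa^*\in J_H$ and $x=a^*(axa^*)a$. Hence $\overline{HC}$ is an equivariant Morita equivalence, and it identifies the map of local systems $K(H)\to K(\cM)$ with $K(C)\to K(\cM)$.

Let $\bK_\Gamma=\bK(\ell^2\Gamma\otimes\ell^2\N)$ with the action by left translation. For a $\Gamma$-algebra $B$ put
\[
    \widehat B=(B\otimes\bK_\Gamma)_\infty\ .
\]
Fix a left F\o lner sequence $(F_k)$, and let $p_k$ be the rank one projection onto $\sum_{g\in F_k}\delta_g\otimes\delta_1$. Then $\iota(b)=(b\otimes p_k)_k$ is a natural equivariant embedding $\iota\colon B\to\widehat B$.

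\begin{lemma}\label{lem:retract}
Let $J_0\subset J_H$ and $T\subset J$ be separable invariant $C^*$-subalgebras, and let $T_1\subset\widehat{J_0}$ be a separable invariant $C^*$-subalgebra containing $\iota(J_0)$. There are a positive contraction $e\in I$ acting as a unit on $J_0$, elements $s_1,s_2,\ldots\in I$ with
\[
    s_i^*s_j=\delta_{i,j}e\ ,\qquad Ts_i=0\ ,
\]
and an equivariant $*$-homomorphism $r\colon T_1\to J_H$ with $r\iota(x)=s_1xs_1^*$. If $\omega$ is an ultrafilter, then $\norm{r((x_k)_k)}\ge\liminf_k\norm{x_k}$.
\end{lemma}
\begin{proof}
The algebra $J_0$ is an ideal in $C^*(J_0,u)$ annihilated by all $u_{g,k}-1$, so Lemma~\ref{lem:seq}(2) gives $e$. Enlarge $T$ to contain all $u_{g,k}-1$, and choose $a_i$ by Lemma~\ref{lem:seq}(3). Then $a_i\in J_H$, and
\[
    \rho(x\otimes e_{(g,i),(l,j)})=\beta_g(a_i)\,x\,\beta_l(a_j)^*
\]
defines an injective equivariant $*$-homomorphism $\rho\colon J_0\otimes\bK_\Gamma\to J_H$. The sequences
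\[
    \tilde s_i=\Bigl(|F_k|^{-1/2}\sum_{g\in F_k}\beta_g(a_i)\Bigr)_k\in(J_H)_\infty
\]
are invariant and satisfy $\tilde s_i^*\tilde s_j=\delta_{i,j}e$, $T\tilde s_i=0$ and $\rho_\infty\iota(x)=\tilde s_1x\tilde s_1^*$. Now apply Lemma~\ref{lem:seq}(1) to a separable algebra that contains $\rho_\infty(T_1)$, the $\tilde s_i$, $J_0$, $e$ and $T$. Reindexing preserves the equations defining $H$.
\end{proof}

\begin{lemma}\label{lem:kappa}
For separable $\Gamma$-algebras $B$ and $i\in\{0,1\}$ there are maps $\kappa\colon K^h_i(B)\to K_i(\widehat B^\Gamma)$ such that
\[
    \kappa\theta=\iota_*\colon K_i(B^\Gamma)\to K_i(\widehat B^\Gamma)\ ,\qquad
    \theta\kappa=\iota_*\colon K_i^h(B)\to K^h_i(\widehat B)\ .
\]
\end{lemma}
\begin{proof}
The functors $B\mapsto K_i(\widehat B^\Gamma)$ and $B\mapsto K_i^h(\widehat B)$ are split exact. They are also stable. Indeed, for non-zero separable unitary representations $V_1\subset V_2$, Fell absorption identifies both algebras $\bK(V_j)\otimes\bK_\Gamma$ with $\bK_\Gamma$, and the inclusion becomes conjugation by an invariant isometry. Higson's theorem \cite[Theorem~3.2.2]{Hig} states that split exact stable functors on separable $C^*$-algebras are homotopy invariant. Applying it to $A\mapsto K_i((\widehat{A\otimes B})^\Gamma)$, and likewise to the second functor, shows that both are homotopy invariant. By the universal property of $KK^\Gamma$ \cite{Tho98,Mey00} they factor through $KK^\Gamma$, and so does $K^h_i$. Natural transformations between these three functors then commute with all $KK^\Gamma$-classes.

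Let $A_0=\C$ and $A_1=C_0(\R)$ with trivial actions, and let $b_i\in K_i(A_i)$ be a generator. By Proposition~\ref{prop:HK}, every element of $K^h_i(B)$ is $x_*(\theta b_i)$ for a unique $x\in KK^\Gamma(A_i,B)$. Define
\[
    \kappa(x_*\theta b_i)=x_*(\iota_*b_i)\ .
\]
Then $\theta\kappa(x_*\theta b_i)=x_*\theta\iota_*b_i=\iota_*x_*\theta b_i$, which is the second identity. The first holds by naturality on classes $f_*b_i$, where $f\colon A_i\to B^\Gamma$ is a $*$-homomorphism. Every class is a difference of such classes after passing to matrices over the unitisation, so the general case follows from stability and split exactness.
\end{proof}

\begin{prop}\label{prop:theta}
The map $\theta\colon K(I)\to K(J_H)^{h\Gamma}$ is an equivalence.
\end{prop}
\begin{proof}
By Bott periodicity it suffices to consider $\pi_0$ and $\pi_1$. Note that the map $x\mapsto s_1xs_1^*$ in Lemma~\ref{lem:retract} is equivariantly homotopic to the inclusion $J_0\to J_H$ after passing to $2\times2$ matrices.

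Let $z\in K_i(I)$ satisfy $\theta z=0$. There is a separable invariant $J_0\subset J_H$ such that $z$ comes from a class $z_0\in K_i(J_0^\Gamma)$ with $\theta z_0=0$. Then $\iota_*z_0=\kappa\theta z_0=0$. This already holds in $K_i(T_1^\Gamma)$ for a separable invariant $T_1\subset\widehat{J_0}$, and so $z=r_*\iota_*z_0=0$.

Let $x\in K^h_i(J_H)$ come from $x_0\in K^h_i(J_0)$. For a large enough separable $T_1$, the class $\kappa x_0$ comes from some $y\in K_i(T_1^\Gamma)$ with $\theta y=\iota_*x_0$ in $K_i^h(T_1)$. Then $x=r_*\iota_*x_0=\theta r_*y$.
\end{proof}

\subsection{The lifting theorem}
\begin{defn}
Let $\pi\colon A\to A'$ be a unital homomorphism that intertwines two cocycle actions, and let $\bar w$ be a trivialisation in $A'$. A \emph{lift} of $[\bar w]$ is a component of the homotopy fibre of $K(A)^{h\Gamma}\to K(A')^{h\Gamma}$ over $[\bar w]$. Let $\Lift(A,\bar w)$ be the set of those lifts which, after forgetting $\Gamma$, agree with the lift given by $1_A$. A trivialisation $w$ in $A$ with $\pi(w)=\bar w$ determines an element $\lambda(w)\in\Lift(A,\bar w)$.
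\end{defn}

\begin{thm}\label{thm:lift}
Let $(\beta,u)$ be an admissible cocycle action on $C$ and let $\bar w$ be a trivialisation in $\cM$. Every element of $\Lift(C,\bar w)$ is $\lambda(w)$ for a trivialisation $w$ in $C$ over $\bar w$. We have $\lambda(w)=\lambda(w')$ if and only if $w$ and $w'$ are equivalent via a unitary in $1+J$.
\end{thm}
\begin{proof}
Perturbing by unitary lifts of the $\bar w_g$, we may assume $\bar w=1$. We are then in the situation of Section~\ref{sec:fixed}. Put $I_h=I+\C h$, an extension of $\C$ by $I$. By Proposition~\ref{prop:theta}, the map $K(I_h)\to KU$ has the same fibre as $K(H)^{h\Gamma}\to K(\cM)^{h\Gamma}$. Since $\pi_1KU=0$, the lifts of $[\bar w]$ correspond bijectively to the classes in $K_0(I_h)$ that map to $1\in K_0(\C)$.

We first represent these classes by projections. Let $y_m=h\oplus0\in M_m(I_h)$, and let $y=y_m\oplus1_n$, a matrix over the unitisation $I_h^+$. Congruences below are modulo $I$.

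\begin{claim*}
For a finite set $Y\subset M_{m+n}(I)$ there is a unitary $U\in M_{m+n}(I_h^+)$ commuting with $y$ such that, for all $x\in Y$, we have $UxU^*\in M_m(I)\oplus0$, and $UxU^*=x$ if $x\in M_m(I)\oplus0$.
\end{claim*}
Apply Lemma~\ref{lem:retract}, with $J_0$ containing the entries of the elements of $Y$, and with $T$ containing $J_0$ and $1-h$. The row $s=(s_1,\dots,s_n)$ satisfies $s^*s=e1_n$ and $hs=s$. Let $U$ act as
\[
    \begin{pmatrix}(1-ss^*)^{1/2}&s\\-s^*&(1-s^*s)^{1/2}\end{pmatrix}
\]
on the first coordinate and the last $n$ coordinates, and as the identity on the others. It commutes with $y$. Since $s^*J_0=0$ and $(1-e)J_0=0$, it maps a column $(\xi_1,\dots,\xi_m,\eta)$ over $J_0$ to $(\xi_1+s\eta,\xi_2,\dots,\xi_m,0)$. This proves the claim, which has two consequences.

\begin{enumerate}[(a)]
\item \emph{Every class in $K_0(I_h)$ over $1$ contains a projection $p\equiv y_m$ for some $m$.} Write the class as $[q]-[1_n]$. Unitaries over $I_h^+/I\cong\C^2$ lift, so we may assume $q\equiv y$. The claim for $q-y$ gives $UqU^*=p\oplus1_n$.
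\item \emph{If two projections $p,p'\equiv y_m$ have the same class, then they are equivalent via a partial isometry $V'\equiv y_m$, possibly after enlarging $m$.} For some $n$ there is a partial isometry $V$ from $p\oplus1_n$ to $p'\oplus1_n$. Multiplying it by an exponential in the corner of $p\oplus1_n$, we may assume $V\equiv y$. Apply the claim to $V-y$, $(p-y_m)\oplus0$ and $(p'-y_m)\oplus0$. Then $U$ commutes with $p\oplus1_n$ and $p'\oplus1_n$, and $UVU^*=V'\oplus1_n$.
\end{enumerate}
The same argument proves (b) for $J\subset J+\C1$ in place of $I\subset I_h$, with $h=1$ and the $a_i$ of Lemma~\ref{lem:seq}(3) in place of the $s_i$.

Now take an element of $\Lift(C,\bar w)$ and represent it by $p$ as in (a). After forgetting $\Gamma$ it is the class of the unit in $K_0(J+\C1)$. By (b) for $J$ there is a column $v$ over $C$ with
\begin{equation}\label{eqn:column}
    v^*v=1\ ,\qquad vv^*=p\ ,\qquad\pi(v)=(1,0,\dots,0)^t\ .
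\end{equation}
Put $w_g=v^*\beta_g(v)$, a unitary in $1+J$. As $p$ is invariant with entries in $H$,
\[
    w_g\beta_g(w_k)u_{g,k}=v^*p\,u_{g,k}\beta_{gk}(v)=w_{gk}\ .
\]
So $w$ is a trivialisation, and $v$ is an isomorphism from the equivariant module given by $w$ to $pC^m$ that is the identity modulo $J$. Hence $\lambda(w)$ is the given lift.

Conversely, every trivialisation $w$ in $1+J$ arises in this way. Choose an invariant local unit $e\in J$ for all $u_{g,k}-1$ and $w_g-1$. Choose $a\in J$ with $a^*\beta_g(a)=\delta_{g,1}e$ that is annihilated on the left by the invariant algebra generated by the $u_{g,k}-1$. The cocycle identity for $w$ gives
\[
    \beta_g\bigl(\beta_l(a)w_l^*\bigr)=\beta_{gl}(a)w_{gl}^*\,w_g\ .
\]
Reindexing the sequence $|F_k|^{-1/2}\sum_{l\in F_k}\beta_l(a)w_l^*$ therefore gives $s\in J$ with $s^*s=e$, $u_{g,k}s=s$ and $\beta_g(s)=sw_g$. The column $v=((1-e)^{1/2},s)^t$ satisfies $\beta_g(v)=vw_g$ and \eqref{eqn:column} for the projection $p=vv^*\in M_2(I_h)$.

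Finally, let $w,w'$ have columns $v,v'$. If $\lambda(w)=\lambda(w')$, then (b) gives an invariant partial isometry $V'$ from $vv^*$ to $v'v'^*$, and $v'^*V'v\in1+J$ implements an equivalence between $w$ and $w'$. The converse is clear.
\end{proof}

\section{Absorption and the vanishing of \texorpdfstring{$2$}{2}-cocycles}\label{sec:unique}

\subsection{Absorption}
Here $\omega$ is an ultrafilter. The first step moves trivialisations into relative commutants.

\begin{prop}\label{prop:transfer}
Let $E=D_\omega\cap S'$, let $\varphi\colon D\to E$ be a unital embedding and put $C=E\cap\varphi(D)'$. Let $(\beta,u)$ be an admissible cocycle action on $E$ that preserves $\varphi(D)$ and satisfies $u_{g,k}\in C$. Then the inclusion $C\subset E$ induces a bijection on equivalence classes of trivialisations.
\end{prop}
\begin{proof}
Since $C^*(S,\varphi(D))\cong D$, Section~\ref{sec:lift} applies to both algebras. Denote their ideals and quotients by $J_C\subset J_E$ and $\cM_C\subset\cM_E$.

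The inclusion $J_C\subset J_E$ is a $K$-equivalence. Indeed, let $T_0\subset J_C$ and $T_0\subset T\subset J_E$ be separable subalgebras. By \eqref{eqn:ssa} there are a unital embedding $\varphi'\colon D\to E\cap T'$ and a unitary $z\in E\cap T_0'$ with $\Ad(z)\varphi'=\varphi$. So $\Ad(z)$ maps $T$ into $J_C$ and fixes $T_0$. As $\Ad(z)$ acts trivially on $K_*(J_E)$, this gives surjectivity and injectivity on $K$-groups.

By Theorem~\ref{thm:Popa} and Lemma~\ref{lem:seq}(4), there is a trivialisation $\bar w$ in $\cM_C$, and every trivialisation in $C$ or in $E$ is equivalent to one over $\bar w$. By the previous paragraph $\Lift(C,\bar w)\to\Lift(E,\bar w)$ is bijective. Theorem~\ref{thm:lift} now gives surjectivity.

For injectivity, let $w,w'$ be trivialisations in $C$ over $\bar w$ that are equivalent via $v\in U(E)$. Then $\pi(v)$ lies in the von Neumann algebra of fixed points of $\beta^{w}$ in $\cM_E$, so it is the exponential of $i\bar x$ for a fixed self-adjoint $\bar x$. If $x$ is a self-adjoint lift and $e$ is a $\beta^w$-invariant local unit for all $\beta^w_g(x)-x$, then $(1-e)x(1-e)$ is a fixed lift. Its exponential stabilises $w$, so we may assume $v\in1+J_E$. Then $\lambda(w)=\lambda(w')$ in $E$, hence in $C$, and Theorem~\ref{thm:lift} shows that $w$ and $w'$ are equivalent in $C$.
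\end{proof}

\begin{thm}\label{thm:absorb}
Let $(\alpha,u)$ be a strongly outer anomalous action and $\gamma$ a strongly outer action of $\Gamma$ on $D$. Then $(\alpha,u)$ is cocycle conjugate to $(\alpha\otimes\gamma,u\otimes1)$.
\end{thm}
\begin{proof}
We verify the two hypotheses of the equivariant McDuff argument \cite{Sza18}.

First let $E=(D\otimes D)_\omega$ with $\beta=\gamma\otimes\gamma$. Choose $v\in U(E)$ with $v(1\otimes d)v^*=d\otimes1$ for all $d$. The $1$-cocycle $v\beta_g(v)^*$ lies in $C=E\cap(D\otimes1)'$ and is a coboundary in $E$. By Proposition~\ref{prop:transfer} it equals $y\beta_g(y)^*$ for some $y\in U(C)$. So $z=y^*v$ is an invariant unitary with $z(1\otimes d)z^*=d\otimes1$.

Next let $E=D_\omega\cap D'$. Inner automorphisms of $D$ act trivially on $E$, so $\alpha$ induces an admissible action on $E$. By \eqref{eqn:ssa} there are a unital embedding $\varphi\colon D\to E$ and unitaries $w_g\in E$ with $\alpha_g^w\varphi=\varphi\gamma_g$. The cocycle $1^w$ commutes with $\varphi(D)$, and $w^*$ is a trivialisation of $(\alpha^w,1^w)$ in $E$. By Proposition~\ref{prop:transfer} it is equivalent to a trivialisation $y$ that commutes with $\varphi(D)$. This means $y_gw_g=v\alpha_g(v)^*$ for some $v\in U(E)$. Replacing $\varphi$ by $\Ad(v^*)\varphi$, we obtain $\alpha_g\varphi=\varphi\gamma_g$.

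Write $\beta=\alpha\otimes\gamma$. Applying $\varphi\otimes\id$ to representatives of $z^*$ gives unitaries $v_n\in D\otimes D$ which asymptotically commute with $D\otimes1$ and satisfy
\[
    \norm{\beta_g(v_n)-v_n}\to0\ ,\qquad\operatorname{dist}(v_n^*xv_n,D\otimes1)\to0
\]
for all $g\in\Gamma$ and $x\in D\otimes D$. Pass to a subsequence and put $V_n=v_1\cdots v_n$. By the intertwining argument \cite[Proposition~2.3.5]{Ror} we can arrange that $\psi(d)=\lim_nV_n(d\otimes1)V_n^*$ is an isomorphism $D\to D\otimes D$. We can also arrange $\sum_n\norm{\beta_g(v_n)-v_n}<\infty$ for each $g$. Then the unitaries $W^n_g=V_n\beta_g(V_n)^*$ converge to some $W_g$. Since
\[
    \Ad(V_n)\beta_g=\beta_g^{W^n}\Ad(V_n)\ ,\qquad V_n(u\otimes1)V_n^*=(u\otimes1)^{W^n}\ ,
\]
the pair $(\psi,W)$ is a cocycle conjugacy.
\end{proof}

\begin{rem}\label{rem:unique}
If $\gamma$ and $\gamma'$ are strongly outer actions, then both are cocycle conjugate to $\gamma\otimes\gamma'$. This uniqueness statement is due to Gardella \cite[Corollary~C]{Gar}, who also proved absorption of the Bernoulli shift for genuine actions.
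\end{rem}

\subsection{Vanishing of \texorpdfstring{$2$}{2}-cocycles}

\begin{thm}\label{thm:vanish}
A strongly outer cocycle action $(\alpha,u)$ on $D$ with $\inv(\alpha,u)=0$ has a trivialisation.
\end{thm}
\begin{proof}
Choose a trivialisation $\bar w$ in $\cR$. By assumption there is a map of local systems $KU\to K(D)$ whose composite to $KU_\R$ is homotopic to the unit. By Lemma~\ref{lem:t}(2) it gives a lift of $[\bar w]$ along $K(D)\to K(\cR)$. The fibre of this map is connected, so we have an element of $\Lift(D,\bar w)$. Let $\lambda_0$ be its image in $\Lift(D_\infty,\bar w)$, formed with respect to $D_\infty\to\cR^\infty$. By Theorem~\ref{thm:lift} there is a trivialisation $w=(w^n)_n$ in $D_\infty$ with $\lambda(w)=\lambda_0$, where the $w^n$ are maps $\Gamma\to U(D)$.

Any $\eta\colon\N\to\N$ with $\eta(n)\to\infty$ induces equivariant endomorphisms $\eta^*$ of $D_\infty$ and $\cR^\infty$ which fix $D$ and $\cR$ pointwise. Hence $\lambda(\eta^*w)=\eta^*\lambda_0=\lambda_0$, and $\eta^*w$ is equivalent to $w$ by Theorem~\ref{thm:lift}.

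Enumerate $\Gamma$ as $g_1,g_2,\dots$ and give $U(D)^\Gamma$ the complete metric $\sum_i2^{-i}\norm{w_{g_i}-w'_{g_i}}$. The group $U(D)$ acts isometrically by $(v\cdot w)_g=vw_g\alpha_g(v)^*$. We have just shown that the distance between the orbits of $w^n$ and $w^{\eta(n)}$ tends to zero for every $\eta$. So the orbits form a Cauchy sequence, and along a subsequence there are unitaries $v_n$ such that $v_n\cdot w^n$ converges. We have $u^{v_n\cdot w^n}_{g,k}=v_nu_{g,k}^{w^n}v_n^*\to1$, so the limit is a trivialisation in $D$.
\end{proof}

\section{Realising the invariant}\label{sec:range}
In this section $\omega$ is an ultrafilter and $\gamma$ is the Bernoulli shift on $\cZ$. Note that $\gamma\otimes\gamma$ is conjugate to $\gamma$. We fix a class in $[\cB\Gamma,\cX_\cZ]$, represented by a local system $L$ with fibre $KU$ and a map $t\colon L\to KU_\R$. We first realise it on a non-simple algebra.

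\subsection{A model over the interval}
We use two results of Gabe and Szab\'o \cite[Theorem~B and Theorem~6.2]{GS}. Every separable nuclear $\Gamma$-algebra is $KK^\Gamma$-equivalent to a stable Kirchberg algebra with an outer action, and every $KK^\Gamma$-equivalence between two such actions is the class of a cocycle conjugacy. Non-zero projections in a Kirchberg algebra with the same $K_0$-class are equivalent. Hence actions and conjugacies that preserve the class of a projection restrict, after a perturbation, to cocycle actions and cocycle conjugacies of the corner; compare \cite[Section~4.2]{Izu}.

\begin{const}\label{const:B}
By Proposition~\ref{prop:HK}(2) and the above, there is an outer cocycle action on $\Oi$ with local system $L$. We denote $\Oi$ with this cocycle action by $\OL$.

The group $\pi_0L_{h\Gamma}$ is countable, so by \eqref{eqn:injective} the map $t$ factors through a map $t_k\colon L\to KU_k$ for a countable subfield $k\subset\R$. Let $Q\subset\cR$ be the unital simple AF algebra with ordered $K_0$-group $(k,k_+,1)$, equipped with the trivial action. It has a unique trace, and $K(Q)=KU_k$. Let $N=Q\otimes\Oi$, where $\Oi$ carries any outer action. The inclusion $j_0\colon Q\to N$ is an equivariant $K$-equivalence.

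The map $t_k$ and the multiplication of $k$ give an equivalence of local systems
\[
    K(Q\otimes\OL)\simeq KU_k\otimes L\to KU_k\simeq K(N)
\]
that preserves the class of the unit. By Proposition~\ref{prop:HK}(1) it is induced by a cocycle conjugacy $(\vartheta,w)\colon Q\otimes\OL\to N$. Let $j_1\colon\OL\to N$ be the restriction of $(\vartheta,w)$. Then $K(j_1)\simeq K(j_0)\circ t_k$. Define
\[
    B=\{f\in C([0,1],N): f(0)\in Q\otimes1,\ f(1)\in\vartheta(1\otimes\OL)\}\ .
\]
The group $U(N)$ is connected, so there are paths $w_g(s)$ from $1$ to $w_g$. Perturbing the action on the fibre over $s$ by $w(s)$ defines a cocycle action on $B$.
\end{const}

The evaluations at the end points are cocycle morphisms $\ev_0\colon B\to Q$ and $\ev_1\colon B\to\OL$. They exhibit $K(B)$ as the homotopy pullback of $K(j_0)$ and $K(j_1)$. Consequently
\begin{equation}\label{eqn:KB}
    K(\ev_1)\colon K(B)\to L\ \text{ is an equivalence, and }\ K(\ev_0)\simeq t_k\circ K(\ev_1)\ .
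\end{equation}
The algebra $B$ is nuclear and satisfies the UCT, so $\C\to B$ is a $KK$-equivalence. Its fibres are simple, and only the one over $0$ has a tracial state. Thus $B$ has a unique tracial state, which factors through $\ev_0$.

Call a unital $\Gamma$-algebra \emph{contractible} if its identity map is equivariantly homotopic to a character.

\begin{lemma}\label{lem:Xi}
There are a separable nuclear contractible $\Gamma$-algebra $X$ and a cocycle morphism $\Xi\colon B\to B\otimes X$ whose composite with the evaluation at any $s\in[0,1]$ is injective.
\end{lemma}
\begin{proof}
Consider the contractible $\Gamma$-algebras
\[
    X_0=\{f\in C([0,1],\Oi):f(0)\in\C\}\ ,\qquad X_1=\{f\in C([0,1],Q):f(1)\in\C\}\ .
\]
The inclusion is a cocycle morphism $i_0\colon B\to Q\otimes X_0$ with unitaries $w_g(\cdot)$. Applying $\vartheta^{-1}$ pointwise gives an injective cocycle morphism $i_1\colon B\to\OL\otimes X_1$, whose unitaries are the images of $w_g(\cdot)w_g^*$. The contractions of $X_0$ and $X_1$ deform $i_0$ to $\ev_0$ and $i_1$ to $\ev_1$. The cocycle morphisms $(\ev_s,w(s))\colon B\to N$ form a path from $j_0\ev_0$ to $j_1\ev_1$. Concatenating, we get a path of cocycle morphisms
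\[
    \Phi_s\colon B\to N\otimes X_0\otimes X_1\ ,\qquad\Phi_0=j_0i_0\ ,\quad\Phi_1=j_1i_1\ .
\]
Put $X=X_0\otimes X_1\otimes C[0,1]$ and $\ell(s,y)=\min\{1,\max\{0,2s-y\}\}$. Define a path of cocycle morphisms $\Xi_s\colon B\to N\otimes X$ by taking $\Phi_{\ell(s,y)}$ at the point $y\in[0,1]$. We have $\ell(0,y)=0$ and $\ell(1,y)=1$, so $\Xi_0$ factors through $j_0$ and $\Xi_1$ through $j_1$. If $v_g(s)$ are the unitaries of $\Xi_s$, then $s\mapsto v_g(s)w_g(s)^*$ lies in $B\otimes X$, and with these unitaries the path is a cocycle morphism $B\to B\otimes X$. For every $s$ there is a $y$ with $\ell(s,y)\in\{0,1\}$. As $\Phi_0$ and $\Phi_1$ are injective, so is $\Xi_s$.
\end{proof}

\subsection{Collapsing the interval}
The next lemma is an equivariant form of Voiculescu's argument for the quasidiagonality of cones \cite{Voi}.

\begin{lemma}\label{lem:cone}
Every separable contractible $\Gamma$-algebra $X$ has a unital equivariant embedding $j\colon X\to(\cZ_\omega,\gamma)$.
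\end{lemma}
\begin{proof}
We use Section~\ref{sec:fixed} with $C=\cZ_\omega$ and $u=1$. A local unit for any non-zero element of $J$ is an invariant positive element $e_0\in J$ of norm one. Let $J_0=C^*(e_0)$. Represent $X$ faithfully and covariantly on $\ell^2\Gamma\otimes\ell^2\N$, and choose an approximate unit $(h_k)$ of $\bK_\Gamma$ that is quasicentral for $X$ and for the unitaries of $\Gamma$. Then
\[
    f\otimes x\mapsto\bigl(f(e_0\otimes h_k)(1\otimes x)\bigr)_k
\]
defines an equivariant $*$-homomorphism $C_0((0,1],X)\to\widehat{J_0}$. Evaluating $e_0$ at $1$ and taking the strong limit in $k$ shows that the image $(x_k)_k$ of a function $F$ satisfies $\liminf_k\norm{x_k}\ge\norm{F(1)}$.

Let $X'$ be the kernel of the character to which $X$ contracts. The contraction is an equivariant homomorphism $X'\to C_0((0,1],X)$ that is the inclusion at the point $1$. Composing it with the map above and with $r$ from Lemma~\ref{lem:retract} gives an isometric equivariant homomorphism $X'\to J$. Its unitisation is $j$.
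\end{proof}

Recall that a $*$-homomorphism is \emph{full} if the image of each non-zero element generates the target as an ideal.

\begin{lemma}\label{lem:limit}
Let $A$ be a separable unital nuclear $C^*$-algebra with a unique tracial state and a cocycle action, such that $\C\to A$ is a $KK$-equivalence. Suppose that there is a cocycle morphism $\Psi\colon A\to A_\omega$ for which $\Psi\otimes\id\colon A\otimes\Oi\to(A\otimes\Oi)_\omega$ is full. Then there are a strongly outer cocycle action on $\cZ$ and a cocycle morphism $A\to\cZ_\omega$.
\end{lemma}
\begin{proof}
See the appendix.
\end{proof}

\begin{thm}\label{thm:range}
The map $\inv\colon\cE_D(\Gamma)\to bu_\otimes^0(\cB\Gamma;\R/K_0(D))$ is surjective.
\end{thm}
\begin{proof}
Tensoring with the trivial action on $D$ induces extension of scalars on $\inv$. By Lemma~\ref{lem:X} it therefore suffices to treat $D=\cZ$. Let $B$ be as in Construction~\ref{const:B} and put $A=B\otimes\cZ$, using $\gamma$ on the second factor. Let $\Psi$ be the composite
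\[
    B\otimes\cZ\xrightarrow{\Xi\otimes\id}B\otimes X\otimes\cZ\xrightarrow{\id\otimes j\otimes\id}(B\otimes\cZ\otimes\cZ)_\omega\cong A_\omega\ .
\]
We check that $\Psi\otimes\id_{\Oi}$ is full. Each non-zero ideal of $A\otimes\Oi$ contains an element $b\otimes1\otimes1$ with $b\neq0$. Let $s\in[0,1]$. The primitive ideal space of $B\otimes X$ is $[0,1]\times\operatorname{Prim}(X)$, and $\Xi(b)$ does not vanish at $s$. So the ideal generated by $\Xi(b)$ contains some $f\otimes x$ with $f\in C[0,1]$, $f(s)\neq0$ and $x\neq0$. The non-zero element $j(x)\otimes1\otimes1$ is full in the simple algebra $(\cZ\otimes\cZ\otimes\Oi)_\omega$. Hence the ideal generated by $\Psi(b\otimes1)\otimes1$ contains $f\otimes1$. Since $s$ was arbitrary, it contains $1$.

Lemma~\ref{lem:limit} now gives a strongly outer cocycle action $(\alpha,u)$ on $\cZ$ and a cocycle morphism $\Theta\colon A\to\cZ_\omega$. The inclusion $\cZ\to\cZ_\omega$ is a $K$-equivalence. For $K_0$ this holds because projections over $\cZ$ are classified by their integer trace. For $K_1$ it holds because $\cZ_\omega$ has stable rank one and $U(\cZ)$ has bounded exponential length \cite{Lin}. As $\Theta$ is unital, \eqref{eqn:KB} gives equivalences of local systems
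\[
    L\simeq K(A)\xrightarrow{K(\Theta)}K(\cZ_\omega)\simeq K(\cZ)\ .
\]
It remains to compare the maps to $KU_\R$. By uniqueness of the trace, the composite $A\to\cZ_\omega\to\cR^\omega$ factors through $\ev_0\otimes\id\colon A\to Q\otimes\cZ$ and extends to a cocycle morphism $Q''\vt\cZ''\to\cR^\omega$. The action on the factor $Q''$ is trivial. By Lemma~\ref{lem:t}(1) and (2), the composite $K(A)\to K(\cR^\omega)\to KU_\R$ is therefore $K(\ev_0)$ followed by the constant map $KU_k\to KU_\R$. By \eqref{eqn:KB} this is $t$. On the other hand $t_{\cR^\omega}$ restricts to $t_\cR$. So $\inv(\alpha,u)$ is the class of $(L,t)$.
\end{proof}

\section{The classification of cocycle actions and \texorpdfstring{$\Gamma$}{Gamma}-kernels}\label{sec:main}

\subsection{Proofs of the main theorems}
Fix a strongly outer action $\gamma$ on $D$. By Theorem~\ref{thm:absorb} its class is a unit of both $\cE_D(\Gamma)$ and $\cF_D(\Gamma)$.

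\begin{proof}[Proof of Theorem~\ref{thm:A}]
The map $\inv$ is a homomorphism of monoids, and it is surjective by Theorem~\ref{thm:range}. It vanishes on cocycle actions that can be perturbed to actions. Conversely, if $\inv(x)=0$, then $x$ can be perturbed to an action by Theorem~\ref{thm:vanish}, and $x=[\gamma]$ by Remark~\ref{rem:unique}. Given any $x$, choose $y$ with $\inv(y)=-\inv(x)$. Then $x\otimes y=[\gamma]$. So $\cE_D(\Gamma)$ is a group, and $\inv$ is a surjective homomorphism with trivial kernel.

Fibrewise $K$-theory identifies $\cB\!\Aut_0(D\otimes\bK)$ with $BSL_1(KU_D)$ \cite{DP15}. Under this identification the bundle $E\Gamma\times_\Gamma(D\otimes\bK)$ of the stabilised action is the local system $K(D)$. The last statement thus follows from Lemma~\ref{lem:X}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The complex conjugate algebra $\overline D$ is isomorphic to $D$. The conjugate $\bar x$ of $x\in\cF_D(\Gamma)$ has the opposite obstruction, so $x\otimes\bar x$ comes from $\cE_D(\Gamma)$ and is invertible. Hence $\cF_D(\Gamma)$ is a group.

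Put $\mu=K_0(D)/\Z$. This is a direct summand of $\T$, so $H^n(\Gamma,\mu)$ is a subgroup of $H^n(\Gamma,\T)$, and the latter maps onto $H^n(\Gamma,\R/K_0(D))$. The homomorphism $\ob$ takes values in $H^3(\Gamma,\mu)$ by \cite{EGP}, see also \cite[Section~2]{Izu}. Its kernel is the image of $\cE_D(\Gamma)$. A cocycle action induces the same $\Gamma$-kernel as $\gamma$, up to conjugacy, if and only if it is cocycle conjugate to $(\gamma,\sigma)$ for a scalar $2$-cocycle $\sigma$. Therefore $\ker(\ob)$ is the cokernel of
\[
    H^2(\Gamma,\T)\to bu_\otimes^0(\cB\Gamma;\R/K_0(D))\ ,\qquad[\sigma]\mapsto\inv(\gamma,\sigma)\ .
\]
This map vanishes on $H^2(\Gamma,\mu)$. Indeed, let $\sigma$ take values in $\mu$ and let $G\to\Gamma$ be the corresponding central extension, a countable amenable group. The pullback of $\sigma$ to $G$ is a coboundary, so $\inv(\gamma,\sigma)$ pulls back to zero. The fibre $\cB\mu$ of $\cB G\to\cB\Gamma$ is $\Z[1/P]$-acyclic, and $P$ is invertible on $\R/K_0(D)$. So the pullback is an isomorphism on $bu_\otimes^0(-;\R/K_0(D))$, and $\inv(\gamma,\sigma)=0$.

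By Lemma~\ref{lem:det}, the image of $H^2(\Gamma,\T)$ now projects isomorphically onto the first summand of
\[
    bu_\otimes^0(\cB\Gamma;\R/K_0(D))=H^2(\Gamma,\R/K_0(D))\oplus bsu_\otimes^0(\cB\Gamma;\R/K_0(D))\ .
\]
So the second summand maps isomorphically onto the cokernel. For $D=\cZ$ we have $\mu=0$.
\end{proof}

\subsection{Consequences}
The long exact sequence of $K_0(D)\to\R\to\R/K_0(D)$ shows exactly how far \eqref{eqn:trafo} is from a bijection.

\begin{cor}\label{cor:LES}
There is an exact sequence
\begin{multline*}
    bu_\otimes^0(\cB\Gamma;K_0(D))\to\prod_{k\ge1}H^{2k}(\Gamma,\R)\to\cE_D(\Gamma)\\
    \to[\cB\Gamma,\cB\!\Aut_0(D\otimes\bK)]\to\prod_{k\ge1}H^{2k+1}(\Gamma,\R)\ .
\end{multline*}
Thus a bundle over $\cB\Gamma$ comes from a cocycle action on $D$ if and only if its real Dixmier--Douady classes vanish.
\end{cor}

\begin{cor}
\begin{enumerate}[(1)]
\item If $\Gamma$ has cohomological dimension at most $5$, then $\cF_\cZ(\Gamma)\cong H^4(\Gamma,\T)$. In dimension at most $3$, all strongly outer $\Gamma$-kernels on $\cZ$ are conjugate.
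\item The groups $\cE_D(\Z^n)$ and $\cF_D(\Z^n)$ are those in Figure~\ref{fig:Zn}, and every cocycle action of $\Z^n$ on $D$ has trivial bundle.
\end{enumerate}
\end{cor}
\begin{proof}
The spectrum $bsu_\otimes\wedge S(\R/\Z)$ has homotopy groups $\T$ in degrees $4,6,\dots$ and no others, which gives (1). For (2), the torus splits stably into spheres. This computes the cohomology groups in Theorems~\ref{thm:A} and~\ref{thm:B}, and it shows that the last map in Corollary~\ref{cor:LES} is injective. For $\Z^n$ every class in $H^3(\Z^n,K_0(D)/\Z)$ is the obstruction of a kernel on $D$ \cite[Section~2]{Izu}, which we make strongly outer by tensoring with $\gamma$. The resulting short exact sequence splits, because its first term is divisible.
\end{proof}

\section{Appendix (Proofs of lemmas)}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:seq}}]
(1) Choose a countable dense invariant $*$-subalgebra of $T_1$ over $\mathbb{Q}[i]$ which meets $T$ and $T_1\cap(T\cap J)_\infty$ in dense subsets. Represent each of its elements $x$ by a double sequence $(x_{k,n})$ in $D$, independent of $k$ if $x\in T$. Consider the following countably many functions of $(k,n)$:
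\begin{itemize}
\item the norms and $2$-norms of the $x_{k,n}$;
\item the norms of their commutators with representatives of generators of $S$;
\item the errors of the representatives with respect to the algebraic operations and the $\beta_g$.
\end{itemize}
Choose decreasing sets $Y_k\in\omega$ with empty intersection such that, for $n\in Y_k$, the first $k$ of these functions exceed their upper limits along $\omega$ by at most $1/k$. For an ultrafilter, require them to be within $1/k$ of their limits. Put $k(n)=k$ for $n\in Y_k\setminus Y_{k+1}$. Then $x\mapsto(x_{k(n),n})_n$ extends to the required homomorphism.

(2) Take an approximate unit of $T_0$ that is quasicentral in the crossed product of $T$ by the group of automorphisms generated by the $\beta_g$, and reindex it by (1).

For (3) and (4) we first show: for a finite set $F\subset\Gamma\setminus\{1\}$ and a countable set $Y\subset\cR^\omega$ there is a projection $q\in\cM$ commuting with $Y$ such that
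\begin{equation}\label{eqn:q}
    \tau(q)=2^{-|F|}\ ,\qquad q\beta_g(q)=0\quad(g\in F)\ .
\end{equation}
Each $\alpha_g$ is aperiodic on $\cR$. By Connes' Rokhlin lemma \cite{Con} there is a central sequence of projections in $\cR$ of trace $1/2$ that $\alpha_g$ asymptotically maps to their complements. Passing to sufficiently fast subsequences, one after the other, we obtain commuting independent projections $q_g\in\cR^\omega$, $g\in F$, with $\alpha_g(q_g)=1-q_g$ which commute with $S$, $Y$ and the unitaries $v_g$. Their product is $q$.

(4) If $\beta_g=\Ad(y)$ on $\cM$ for some $g\neq1$, then a projection $q$ that commutes with $y$ contradicts \eqref{eqn:q}. So the cocycle action is outer. By Theorem~\ref{thm:Popa} any two trivialisations are approximately equivalent, and reindexing in the $2$-norm makes the equivalence exact.

(3) Lift $q$ to a positive contraction $f_0\in C$. By (2) there is an invariant positive contraction $e'\in J$ that commutes with $f_0$ and acts as a unit on $T$ and on the elements $f_0\beta_g(f_0)$, $g\in F$. Then $f=(1-e')f_0$ is a positive lift of $q$ with $Tf=0$ and $f\beta_g(f)=0$ for $g\in F$. All powers of $f$ have trace $2^{-|F|}$, while $e$ has trace zero. Hence there is an $a\in C$ with
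\[
    a^*a=e\ ,\qquad fa=a\ .
\]
For $S=\C1$ this follows from strict comparison in $D$. For $S\cong D$ we conjugate $S$ to the constant copy, and then it is property (SI) of Matui and Sato \cite{MS12b}, see also \cite{KR}. It follows that $a\in J$, $Ta=0$ and $a^*\beta_g(a)=a^*f\beta_g(f)\beta_g(a)=0$ for $g\in F$. Letting $F$ exhaust $\Gamma\setminus\{1\}$ and reindexing gives $a_1$. To obtain $a_{i+1}$, repeat the construction after replacing $T$ by the invariant $C^*$-algebra generated by $T$ and $a_1,\dots,a_i$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:limit}}]
Let $(\beta,u)$ be the cocycle action on $A$, let $w$ be the unitaries of $\Psi$, and let $\tau_A$ be the trace. We construct a generalised inductive limit in the sense of \cite{BK}.

We need two results of Gabe \cite[Theorems~A and~B]{Gab24}, applied to the separable nuclear $\Oi$-stable algebra $A\otimes\Oi$. Every unit-preserving $KK$-class from it to $\Oi$ is realised by a unital embedding. Two unital full homomorphisms from it to a unital algebra are asymptotically unitarily equivalent if they have the same $KK$-class. Since $\C\to A\otimes\Oi$ is a $KK$-equivalence, $\Psi\otimes\id$ is asymptotically unitarily equivalent to a homomorphism with values in the constant copy of $1\otimes\Oi$.

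By the Choi--Effros theorem, $\Psi$ lifts to a sequence of unital completely positive maps $A\to A$. We recursively select maps $\psi_n$ from this sequence, together with perturbations $(\beta^n,u^n)$ of $(\beta,u)$ by maps $W^n\colon\Gamma\to U(A)$. Start with $W^1=1$. At step $n$ we may prescribe $\varepsilon_n>0$ and finite subsets of $A$, of $\Gamma$ and of $A\otimes\Oi$. We then choose a coordinate of the ultrapower, let $\psi_n$ be the corresponding map, and let $W_g^{n+1}$ be the corresponding coordinate of a unitary lift of $\Psi(W^n_g)w_g$. For a suitable coordinate the following holds on the prescribed sets, up to $\varepsilon_n$:
\begin{enumerate}[(a)]
\item $\psi_n$ is multiplicative, $\psi_n\beta^n_g=\beta_g^{n+1}\psi_n$ and $\psi_n(u^n_{g,k})=u^{n+1}_{g,k}$;
\item $\psi_n\otimes\id$ takes values in a unital copy $O_n\subset A\otimes\Oi$ of $\Oi$.
\end{enumerate}
Write $\psi_{m,n}=\psi_{n-1}\cdots\psi_m$, and define $\iota_m\colon A\to A_\infty$ by $\iota_m(a)=(\psi_{m,n}(a))_n$, so that $\iota_m=\iota_n\psi_{m,n}$. Let $A'$ be the closure of $\bigcup_m\iota_m(A)$. Equip $A_\infty$ with the cocycle action $((\beta^n_g)_n,(u^n_{g,k})_n)$.

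At each step we include in the prescribed sets the images of all earlier data, and we let the $\varepsilon_n$ decrease rapidly. Then $\iota_n$ satisfies (a), to any desired accuracy, on any finite set that is known once $\psi_{n-1}$ has been chosen. Let $(b_i)$ be dense in $A$ and put $E_n=\{\psi_{m,n}(b_i):m,i\le n\}$. We use this freedom to arrange three things.
\begin{enumerate}[(i)]
\item The map $\iota_n$ satisfies (a) up to $2^{-n}$ for the first $n$ elements of $\Gamma$, on $E_n$ and on the finitely many products needed to conjugate $E_n$ by the corresponding unitaries $W^n_g$ and to express $u$ in terms of $u^n$ and $W^n$. Then $A'$ is an invariant $C^*$-subalgebra containing the $2$-cocycle. Moreover, the sequence $(\iota_n)_n$ with the unitaries $(\iota_n(W^n_g)^*)_n$ is a cocycle morphism $A\to A'_\omega$.
\item For every tracial state $\sigma$ on $A'$, the state $\sigma\iota_n$ is within $2^{-n}$ of $\tau_A$ on $E_n$. This is possible because, by compactness, a state on $A$ that is sufficiently close to being tracial is close to $\tau_A$ on $E_n$. So $A'$ has at most one tracial state. It has one, given by $(x_n)\mapsto\lim_\omega\tau_A(x_n)$.
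\item Condition (b) holds on the images in $A\otimes\Oi$ of the first $n$ terms of a dense sequence under all $\psi_{m,n}\otimes\id$, $m\le n$. On the finite subset of $O_n$ that witnesses this, $\iota_{n+1}\otimes\id$ is within $2^{-n}$ of a unital homomorphism $O_n\to A'\otimes\Oi$. This is possible because $\Oi$ is semiprojective \cite{Bla}.
\end{enumerate}
By (iii), every finite subset of $A'\otimes\Oi$ is approximately contained in a unital copy of $\Oi$. So $A'\otimes\Oi$ is simple and nuclear, has $K_0=\Z[1]\cong\Z$ and $K_1=0$, and satisfies the UCT \cite{Dad}. The same then holds for $A'$. By (ii) and the classification of unital simple separable nuclear $\cZ$-stable UCT algebras by $K$-theory and traces \cite{CGSTW}, we have $A'\otimes\cZ\cong\cZ$. Tensoring the cocycle action on $A'$ with $\gamma$ makes it strongly outer, and (i) provides the cocycle morphism $A\to(A'\otimes\cZ)_\omega$.
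\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AAS} P.~Antonini, S.~Azzali, G.~Skandalis, \emph{Flat bundles, von Neumann algebras and $K$-theory with $\R/\Z$-coefficients}, J. K-Theory 13 (2014).
\bibitem{Bla} B.~Blackadar, \emph{Semiprojectivity in simple $C^*$-algebras}, Adv. Stud. Pure Math. 38 (2004).
\bibitem{BK} B.~Blackadar, E.~Kirchberg, \emph{Generalized inductive limits of finite-dimensional $C^*$-algebras}, Math. Ann. 307 (1997).
\bibitem{BE} U.~Bunke, A.~Engel, \emph{Additive $C^*$-categories and $K$-theory}, arXiv:2010.14830.
\bibitem{BEL} U.~Bunke, A.~Engel, M.~Land, \emph{A stable $\infty$-category for equivariant $KK$-theory}, arXiv:2102.13372.
\bibitem{BLP} U.~Bunke, M.~Land, U.~Pennig, \emph{A survey on operator $K$-theory via homotopical algebra}, arXiv:2311.17191.
\bibitem{CGSTW} J.~Carri\'on, J.~Gabe, C.~Schafhauser, A.~Tikuisis, S.~White, \emph{Classifying $*$-homomorphisms I: Unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.
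\bibitem{Con} A.~Connes, \emph{Outer conjugacy classes of automorphisms of factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 8 (1975).
\bibitem{Dad} M.~Dadarlat, \emph{Some remarks on the universal coefficient theorem in $KK$-theory}, Math. Scand. 93 (2003).
\bibitem{DP15} M.~Dadarlat, U.~Pennig, \emph{Unit spectra of $K$-theory from strongly self-absorbing $C^*$-algebras}, Algebr. Geom. Topol. 15 (2015).
\bibitem{DP16} M.~Dadarlat, U.~Pennig, \emph{A Dixmier--Douady theory for strongly self-absorbing $C^*$-algebras}, J. Reine Angew. Math. 718 (2016).
\bibitem{EGP} S.~Evington, S.~Gir\'on Pacheco, \emph{Anomalous symmetries of classifiable $C^*$-algebras}, Studia Math. 270 (2023).
\bibitem{Gab20} J.~Gabe, \emph{A new proof of Kirchberg's $\mathcal O_2$-stable classification}, J. Reine Angew. Math. 761 (2020).
\bibitem{Gab24} J.~Gabe, \emph{Classification of $\Oi$-stable $C^*$-algebras}, Mem. Amer. Math. Soc. 293 (2024).
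\bibitem{GS} J.~Gabe, G.~Szab\'o, \emph{The dynamical Kirchberg--Phillips theorem}, Acta Math. 232 (2024).
\bibitem{Gar} E.~Gardella, \emph{A classification theorem for amenable, strongly outer actions}, arXiv:2612.11494.
\bibitem{GIP} S.~Gir\'on Pacheco, M.~Izumi, U.~Pennig, \emph{$G$-kernels and crossed modules}, arXiv:2509.04134.
\bibitem{GPS} S.~Gir\'on Pacheco, G.~Szab\'o, \emph{Classification of anomalous actions of finite groups with the Rokhlin property}, arXiv:2608.09517.
\bibitem{Hig} N.~Higson, \emph{Algebraic $K$-theory of stable $C^*$-algebras}, Adv. Math. 67 (1988).
\bibitem{HK} N.~Higson, G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).
\bibitem{Izu} M.~Izumi, \emph{$G$-kernels of Kirchberg algebras}, arXiv:2309.03441.
\bibitem{Jon} V.~F.~R.~Jones, \emph{Actions of finite groups on the hyperfinite type $II_1$ factor}, Mem. Amer. Math. Soc. 28 (1980).
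\bibitem{KR} E.~Kirchberg, M.~R\o rdam, \emph{Central sequence $C^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. 695 (2014).
\bibitem{Lin} H.~Lin, \emph{Exponentials in simple $\cZ$-stable $C^*$-algebras}, J. Funct. Anal. 266 (2014).
\bibitem{MS12a} H.~Matui, Y.~Sato, \emph{$\cZ$-stability of crossed products by strongly outer actions}, Comm. Math. Phys. 314 (2012).
\bibitem{MS12b} H.~Matui, Y.~Sato, \emph{Strict comparison and $\cZ$-absorption of nuclear $C^*$-algebras}, Acta Math. 209 (2012).
\bibitem{MS14} H.~Matui, Y.~Sato, \emph{$\cZ$-stability of crossed products by strongly outer actions II}, Amer. J. Math. 136 (2014).
\bibitem{May} J.~P.~May, \emph{$E_\infty$ ring spaces and $E_\infty$ ring spectra}, Lecture Notes in Math. 577, Springer, 1977.
\bibitem{Mey00} R.~Meyer, \emph{Equivariant Kasparov theory and generalized homomorphisms}, K-Theory 21 (2000).
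\bibitem{Mey21} R.~Meyer, \emph{On the classification of group actions on $C^*$-algebras up to equivariant $KK$-equivalence}, Ann. K-Theory 6 (2021).
\bibitem{MN} R.~Meyer, R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).
\bibitem{Ocn} A.~Ocneanu, \emph{Actions of discrete amenable groups on von Neumann algebras}, Lecture Notes in Math. 1138, Springer, 1985.
\bibitem{PT} U.~Pennig, G.~Tridimas, \emph{Infinite loop spaces and group actions on strongly self-absorbing $C^*$-algebras}, arXiv:2607.20105.
\bibitem{Pop} S.~Popa, \emph{On the vanishing cohomology problem for cocycle actions of groups on $II_1$ factors}, arXiv:1802.09964.
\bibitem{PSV} S.~Popa, D.~Shlyakhtenko, S.~Vaes, \emph{Classification of regular subalgebras of the hyperfinite $II_1$ factor}, arXiv:1811.06929.
\bibitem{Ror} M.~R\o rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.
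\bibitem{RW} M.~R\o rdam, W.~Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. 642 (2010).
\bibitem{Sch} C.~Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. 192 (2020).
\bibitem{Sza18} G.~Szab\'o, \emph{Strongly self-absorbing $C^*$-dynamical systems}, Trans. Amer. Math. Soc. 370 (2018).
\bibitem{Sza19} G.~Szab\'o, \emph{Actions of certain torsion-free elementary amenable groups on strongly self-absorbing $C^*$-algebras}, Comm. Math. Phys. 371 (2019).
\bibitem{Tho98} K.~Thomsen, \emph{The universal property of equivariant $KK$-theory}, J. Reine Angew. Math. 504 (1998).
\bibitem{Tho00} K.~Thomsen, \emph{Equivariant $KK$-theory and $C^*$-extensions}, K-Theory 19 (2000).
\bibitem{TW} A.~Toms, W.~Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{Voi} D.~Voiculescu, \emph{A note on quasi-diagonal $C^*$-algebras and homotopy}, Duke Math. J. 62 (1991).
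\end{thebibliography}

\end{document}
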